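\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\le{\leqslant} \def\ge{\geqslant}
\def\d{\,{\rm d}}
\def\bA{\mathbb A} \def\bQ{\mathbb Q} \def\bR{\mathbb R} \def\bZ{\mathbb Z}
\def\cA{\mathcal A} \def\cB{\mathcal B} \def\cE{\mathcal E}
\def\cS{\mathcal S} \def\cY{\mathcal Y}
\def\fM{\mathfrak M} \def\fm{\mathfrak m}
\def\SL{\mathrm{SL}} \def\GL{\mathrm{GL}}

\begin{document}
\title{Additive twists of Rankin--Selberg coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be cuspidal newforms that are not twists of one another. By means of effective equidistribution for pairs of horocycles, we save a power in the exponential sum with coefficients $\lambda_f(n)\overline{\lambda_g(n)}$, uniformly in the frequency. We do the same for shifted convolution sums, and we deduce cancellation over the primes.
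\end{abstract}
\maketitle

\section{Introduction}
\label{intro}

In 1929, Wilton \cite{Wil1929} showed that the normalised Fourier coefficients $\lambda(n)$ of the discriminant modular form satisfy
\begin{equation} \label{Wilton}
\sum_{n \le X} \lambda(n) e(\alpha n) \ll X^{1/2} \log X,
\end{equation}
uniformly for $\alpha \in \bR$. His argument applies to any classical cusp form, and Jutila \cite{Jut1987} later removed the logarithm. It is the uniformity in $\alpha$ that makes such a bound useful in the circle method. One expects the estimate $O(X^{1/2+\eps})$ for the coefficients of every cuspidal $L$-function of degree at least two. In degree three, Miller \cite{Mil2006} obtained $O(X^{3/4+\eps})$ by Voronoi summation.

Degree four is where this method stops: when $\alpha$ is a fraction with denominator near $X^{1/2}$, the dual sum is as long as the original. What remains is multiplicativity. Extending a theorem of Montgomery and Vaughan \cite{MV1977}, Jiang, L\"u and Wang \cite{JLW2021} saved a logarithm in higher degree. Such arguments continue to be refined \cite{GL2026, Rob2026}, but they cannot pass $X/\log X$, because a multiplicative function may be altered at will on the primes in $(X/2,X]$. For Rankin--Selberg convolutions of degree four, Huang, Sun and Zhang \cite{HSZ2023} saved a power for certain slowly varying nonlinear phases. We know of no earlier power saving for these coefficients that holds for all linear phases.

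Meanwhile, Lindenstrauss, Mohammadi and Wang \cite{LMW2022} have proved equidistribution theorems with polynomial error terms on arithmetic quotients of $\SL_2(\bR) \times \SL_2(\bR)$. Forni, Kanigowski and Radziwi\l\l\ \cite{FKR2024} applied this work to horocycle orbits sampled at products of two primes. Blomer and Michel \cite{BM2023} studied the joint distribution of pairs of low-lying horocycles by way of sums of Hecke eigenvalues. Here we pass in the other direction, from a pair of horocycles to an exponential sum.

By a \emph{newform} we mean a cuspidal newform of arbitrary level and character, either holomorphic or a Maass form of weight zero. Its Hecke eigenvalues $\lambda_f(n)$ are normalised so that the Ramanujan conjecture reads $|\lambda_f(p)| \le 2$. Throughout, $f$ and $g$ are newforms whose levels divide $M$. We call them \emph{equivalent} if there is a Dirichlet character $\chi$ such that $\lambda_g(p) = \chi(p) \lambda_f(p)$ for all but finitely many primes $p$.

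\begin{thm} \label{thm1}
There exists $\delta = \delta(M) > 0$ such that if $f$ and $g$ are inequivalent then
\begin{equation} \label{MainBound}
\sum_{n \le X} \lambda_f(n) \overline{\lambda_g(n)} e(\alpha n) \ll_{f,g} X^{1-\delta},
\end{equation}
uniformly for $\alpha \in \bR$.
\end{thm}

Some hypothesis is needed, as the case $f=g$, $\alpha = 0$ shows. If $f \ne g$ have level one then, by Ramakrishnan \cite{Ram2000}, the function
\[
\zeta(2s) \sum_{n \ge 1} \lambda_f(n) \lambda_g(n) n^{-s}
\]
is the standard $L$-function of a cusp form on $\GL_4$. We may assume that $\delta < 1/2$, so the bound \eqref{MainBound} passes at once to its coefficients. We do not compute $\delta$, which is very small, and the expected exponent $1/2+\eps$ remains out of reach.

Wilton's proof uses only that a cusp form is bounded on the horocycle $x + i/X$. The sum in \eqref{MainBound} is, after smoothing, $X$ times the correlation between $f$ along $x + \alpha + i/X$ and $g$ along $x+i/X$. We estimate this correlation using three ingredients.
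\begin{enumerate}
\item Major arcs. If $\alpha$ is close to a fraction with small denominator, then the pair of horocycles is a single horocycle on a congruence cover of small degree, and the spectral gap applies.
\item Minor arcs. Otherwise, we show that the pair starts far from every periodic orbit of small volume. It then equidistributes in the product space, by \cite{LMW2022}.
\item Differencing. Following Venkatesh \cite[\S 3]{Ven2010}, we combine equidistribution with mixing to control every Fourier coefficient along the horocycle.
\end{enumerate}
The third ingredient allows a shift, in which case $f$ and $g$ may coincide.

\begin{thm} \label{thm2}
There exists $\delta = \delta(M) > 0$ such that
\[
\sum_{X < n \le Y} \lambda_f(n) \overline{\lambda_g(n+h)} e(\alpha n) \ll_{f,g} X^{1-\delta},
\]
uniformly for $\alpha \in \bR$, integers $1 \le h \le X$ and $X < Y \le 2X$.
\end{thm}

When $\alpha = 0$ this is the shifted convolution problem, for which much stronger savings are known; see \cite{Goo1981, Har2003}, for instance.

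Once the barrier at $X/\log X$ has been passed, sums over primes become accessible. The next result is a degree four analogue of a theorem of Fouvry and Ganguly \cite{FG2014}.

\begin{thm} \label{thm3}
Let $f$ and $g$ be inequivalent holomorphic newforms of weight at least two, and let $B > 0$. Then
\[
\sum_{p \le X} \lambda_f(p) \overline{\lambda_g(p)} e(\alpha p) \ll_{f,g,B} \frac X{(\log X)^B},
\]
uniformly for $\alpha \in \bR$.
\end{thm}

This lets us prescribe a sign in the ternary Goldbach problem, whatever restrictions are placed on the other two summands.

\begin{cor} \label{Goldbach}
In Theorem \ref{thm3}, assume further that $f$ and $g$ have trivial character and no complex multiplication. For each $\eta > 0$ there exist $c>0$ and $N_0$ with the following property. Let $\cA$ and $\cB$ be any sets of primes, let $N \ge N_0$, and suppose that the equation
\begin{equation} \label{ternary}
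N = p + p' + p'' \qquad (p \text{ prime}, \ p' \in \cA, \ p'' \in \cB)
\end{equation}
has at least $\eta N^2 (\log N)^{-3}$ solutions. Then $\lambda_f(p) \lambda_g(p) > 0$ for at least $cN^2 (\log N)^{-3}$ of them, and the same is true of the inequality $\lambda_f(p) \lambda_g(p) < 0$.
\end{cor}

The depth of these results lies in \cite{LMW2022}. What makes that theorem applicable is a match of scales: the trivial bound for our sum corresponds to the bound $O(1)$ for the horocycle integral, so any polynomial rate of equidistribution is enough. We do not know how to arrange this for a general cusp form on $\GL_4$.

In \S \ref{integral} we express our sums as horocycle integrals and state the main estimate. The consequences of the spectral gap that we need are collected in \S \ref{mixing}. The major and minor arcs occupy \S \ref{major} and \S \ref{minor}. We deduce Theorems \ref{thm1} and \ref{thm2} in \S \ref{cutoff}, and we prove Theorem \ref{thm3} and its corollary in \S \ref{primes}.

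We write $e(x) = e^{2 \pi i x}$, and $\tau_k$ denotes the $k$-fold divisor function. Unless they are declared absolute, implied constants may depend on $f$, $g$ and $M$, but never on $\alpha$ or $h$. Put $G = \SL_2(\bR)$ and $\Gamma = \Gamma_1(M)$, and let
\[
u(x) = \begin{pmatrix} 1 & x \\ 0 & 1 \end{pmatrix}, \qquad
a(y) = \begin{pmatrix} y^{1/2} & 0 \\ 0 & y^{-1/2} \end{pmatrix}.
\]
For $\sigma \in G$, let $|\sigma|$ be the largest absolute value of an entry. The invariant probability measure on a quotient by a lattice is always called $\mu$. Derivatives are taken along left-invariant vector fields from a fixed basis of the Lie algebra. For a smooth function $\Psi$ on $G$, we write $\| \Psi \|$ for the sum of the supremum norms of $\Psi$ and of its first derivatives.

\section{The horocycle integral}
\label{integral}

If $f$ has weight $k$, where $k = 0$ for a Maass form, then we lift it to $\Gamma \backslash G$ by
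\[
\phi_f(\sigma) = (\sigma_{21} i + \sigma_{22})^{-k} f(\sigma i).
\]
This function is smooth and has mean zero. It decays rapidly in the cusps, as do all of its derivatives, so in particular they are bounded. Its Fourier expansion is
\begin{equation} \label{Fourier}
\phi_f(u(x)a(y)) = y^{1/2} \sum_{n \ne 0} \lambda_f(n) W_f(|n|y) e(nx).
\end{equation}
In the holomorphic case $W_f(t) = t^{(k-1)/2} e^{-2 \pi t}$, and $\lambda_f(n) = 0$ for $n<0$. For a Maass form with spectral parameter $r$ we have $W_f(t) = K_{ir}(2 \pi t)$. In both cases $W_f$ is real and smooth on $(0,\infty)$, decays exponentially, and is positive for large $t$. The same notation applies to $g$.

For $\alpha \in \bR$ and $0 < y \le 1$, define the $1$-periodic function
\[
\Phi(x) = \phi_f(u(x+\alpha)a(y)) \overline{\phi_g(u(x)a(y))},
\]
and for $h \in \bZ$ put
\[
I(\alpha,h;y) = \int_0^1 \Phi(x) e(hx) \d x.
\]
By \eqref{Fourier} and orthogonality,
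\begin{equation} \label{unfold}
I(\alpha,h;y) = y \sum_{n \ne 0, -h} \lambda_f(n) \overline{\lambda_g(n+h)} W_f(|n|y) W_g(|n+h|y) e(\alpha n).
\end{equation}
Our main estimate is as follows.

\begin{lemma} \label{key}
There exists $\delta_0 = \delta_0(M) > 0$ such that
\[
I(\alpha,h;y) \ll y^{\delta_0} \qquad (\alpha \in \bR, \ 0 < y \le 1)
\]
for all integers $h \ne 0$. If $f$ and $g$ are inequivalent then this also holds for $h=0$.
\end{lemma}

In proving this we may suppose that $0 \le \alpha \le 1$ and, as $\Phi$ is bounded, that $y$ is small. The factor $e(hx)$ will be removed by van der Corput's inequality.

\begin{lemma} \label{vdC}
Let $F$ be continuous and $1$-periodic, let $h \in \bZ$, and let $K, y > 0$. Then
\[
\Bigl| \int_0^1 F(x) e(hx) \d x \Bigr|^2 \le \frac2K \int_0^K \Bigl| \int_0^1 F(x+ty) \overline{F(x)} \d x \Bigr| \d t.
\]
\end{lemma}

\begin{proof}
By periodicity, the integral on the left equals
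\[
\int_0^1 e(hx) \cdot \frac1K \int_0^K F(x+ty) e(hty) \d t \d x.
\]
Write $C(t)$ for the inner integral on the right hand side of the lemma. The Cauchy--Schwarz inequality in $x$ bounds the left hand side by
\[
K^{-2} \int_0^K \int_0^K |C(t-t')| \d t \d t',
\]
and it remains to note that $|C(-t)| = |C(t)|$.
\end{proof}

These shifts are right translations on $G$, since
\begin{equation} \label{commute}
u(x) a(y) u(t) = u(x+ty) a(y).
\end{equation}
The adjoint action of $u(t)$ has norm $O(1+t^2)$. Hence a derivative of order $j$ of $z \mapsto \Psi(zu(t))$ is a linear combination of derivatives of order $j$ of $\Psi$, evaluated at $zu(t)$, with coefficients $O_j((1+|t|)^{2j})$. We use this without further comment.

\section{Mixing}
\label{mixing}

Selberg's spectral gap \cite{Sel1965} and the standard bounds for matrix coefficients \cite{CHH1988} give the following estimate; see \cite[\S 9.1]{Ven2010}.

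\begin{lemma} \label{decay}
There is an absolute constant $\theta \in (0,1/2)$ with the following property. If $\Gamma'$ is a congruence subgroup of $\SL_2(\bZ)$, the functions $\Psi_1, \Psi_2$ are smooth on $\Gamma' \backslash G$, and $\sigma \in G$, then
\[
\int \Psi_1(z\sigma) \Psi_2(z) \d \mu(z) = \int \Psi_1 \d \mu \int \Psi_2 \d \mu + O(|\sigma|^{-\theta} \| \Psi_1 \| \| \Psi_2 \|).
\]
The implied constant is absolute.
\end{lemma}

We shall need the equidistribution of closed horocycles with polynomial dependence on the level. To make the dependence visible we include the proof, which is Margulis's thickening argument \cite{KM1996}.

\begin{lemma} \label{horocycle}
Let $\Gamma'$ be a congruence subgroup of index $D$ in $\SL_2(\bZ)$, with $u(1) \in \Gamma'$. If $\Psi$ is smooth on $\Gamma' \backslash G$ and $0 < y \le 1$, then
\[
\int_0^1 \Psi(u(x)a(y)) \d x = \int \Psi \d \mu + O(D y^{\theta/8} \| \Psi \|),
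\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
Let $P$ be the group of lower triangular matrices in $G$ with positive diagonal entries. The map $(x,\rho) \mapsto u(x) \rho$ is a diffeomorphism from $\bR \times P$ onto an open subset of $G$, on which Haar measure is $\d x \d \rho$ for a right Haar measure $\d \rho$ on $P$. The volume $V$ of $\Gamma' \backslash G$ is $O(D)$.

Put $\eta = y^{\theta/8}$. Choose a smooth function $\xi \ge 0$ on $P$, supported within distance $\eta$ of the identity, such that $\int \xi \d \rho = 1$ and such that $\xi$ and its first derivatives are $O(\eta^{-3})$. Extend it to $G$ by setting $\xi(u(x)\rho) = \xi(\rho)$, and $\xi = 0$ elsewhere. Let
\[
\Xi(z) = \sum_{\gamma \in u(\bZ) \backslash \Gamma'} \xi(\gamma z).
\]
For each nonzero term we may choose $\gamma$ so that $\gamma z$ lies in a fixed compact set. As $\Gamma' \subseteq \SL_2(\bZ)$, there are $O(1)$ such terms, and so $\| \Xi \| \ll \eta^{-3}$.

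Unfolding gives $V \int \Xi \d \mu = 1$ and
\[
V \int \Psi(z a(y)) \Xi(z) \d \mu(z) = \int_0^1 \int_P \Psi(u(x) \rho a(y)) \xi(\rho) \d \rho \d x.
\]
By Lemma \ref{decay}, the left hand side is
\[
\int \Psi \d \mu + O(D y^{\theta/2} \eta^{-3} \| \Psi \|).
\]
The matrix $a(y)^{-1} \rho a(y)$ is obtained from $\rho$ by multiplying the lower left entry by $y$, so it is within $O(\eta)$ of the identity when $\xi(\rho) \ne 0$. The right hand side is therefore
\[
\int_0^1 \Psi(u(x)a(y)) \d x + O(\eta \| \Psi \|).
\]
Comparing the two expressions proves the lemma.
\end{proof}

\section{The major arcs}
\label{major}

Put
\begin{equation} \label{Qdef}
Q = y^{-\theta^2/512}.
\end{equation}
Let $\fM$ be the set of $\alpha \in [0,1]$ for which there exist integers $b$ and $q$, not necessarily coprime, such that
\[
1 \le q \le Q, \qquad |\alpha - b/q| \le Qy.
\]
Let $\fm = [0,1] \setminus \fM$.

In this section $\alpha \in \fM$. Write $\alpha = b/q + sy$, so that $|s| \le Q$, and define
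\[
\Psi(z) = \phi_f(u(b/q) z u(s)) \overline{\phi_g(z)} \qquad (z \in G).
\]
By \eqref{commute} we have $\Phi(x) = \Psi(u(x)a(y))$. Moreover,
\begin{equation} \label{PsiNorm}
\Psi(z) \ll 1, \qquad \| \Psi \| \ll Q^2.
\end{equation}

Let $\Gamma' = \Gamma_1(Mq^2)$, which has index $O(Q^4)$ in $\SL_2(\bZ)$. With $r = b/q$ and $\gamma \in \Gamma'$, the matrix
\[
u(r) \gamma u(-r) = \begin{pmatrix} \gamma_{11} + r \gamma_{21} & \gamma_{12} + r(\gamma_{22} - \gamma_{11}) - r^2 \gamma_{21} \\ \gamma_{21} & \gamma_{22} - r \gamma_{21} \end{pmatrix}
\]
lies in $\Gamma$. Thus $\Psi$ is a function on $\Gamma' \backslash G$. We denote its mean by $E = \int \Psi \d \mu$.

\begin{lemma} \label{majorbound}
For $\alpha \in \fM$ and $h \in \bZ$, we have
\[
I(\alpha,h;y) = E \cdot 1_{h=0} + O(y^{\theta^2/128}).
\]
\end{lemma}

\begin{proof}
Put $\Psi_0 = \Psi - E$ and $F = \Phi - E$. For $t \ge 0$, let
\[
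\Theta_t(z) = \Psi_0(zu(t)) \overline{\Psi_0(z)}.
\]
From \eqref{PsiNorm} and Lemma \ref{decay} we obtain
\[
\| \Theta_t \| \ll Q^2 (1+t)^2, \qquad \int \Theta_t \d \mu \ll Q^4 (1+t)^{-\theta}.
\]
Hence, by \eqref{commute} and Lemma \ref{horocycle},
\begin{align*}
\int_0^1 F(x+ty) \overline{F(x)} \d x &= \int_0^1 \Theta_t(u(x)a(y)) \d x \\
&\ll Q^4 (1+t)^{-\theta} + Q^6 (1+t)^2 y^{\theta/8}.
\end{align*}
Lemma \ref{vdC}, with $K = y^{-\theta/32}$, now gives
\[
|I(\alpha,h;y) - E \cdot 1_{h=0}|^2 \ll Q^4 y^{\theta^2/32} + Q^6 y^{\theta/16}.
\]
By \eqref{Qdef}, this is $O(y^{\theta^2/64})$.
\end{proof}

The next lemma is the only point in the proof of Lemma \ref{key} at which inequivalence is used.

\begin{lemma} \label{vanish}
If $f$ and $g$ are inequivalent then $E = 0$.
\end{lemma}

\begin{proof}
Let $\bA$ be the adele ring of $\bQ$, and let $\pi_f$ and $\pi_g$ be the irreducible subrepresentations of $L^2(\bR_{>0} \GL_2(\bQ) \backslash \GL_2(\bA))$ generated by the adelic lifts of $f$ and $g$. These lifts restrict to $\phi_f$ and $\phi_g$ on $G$. Translate the lift of $f$ on the right, by $u(s)$ at the real place and by $u(-b/q)$ at the finite places, and call the result $F_1 \in \pi_f$. By left invariance under $u(b/q) \in \GL_2(\bQ)$, the restriction of $F_1$ to $G$ is $\phi_f(u(b/q) z u(s))$. Let $F_2 \in \pi_g$ be the lift of $g$.

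Consider the continuous function
\[
J(t) = \int_{\SL_2(\bQ) \backslash \SL_2(\bA)} (F_1 \overline{F_2}) (z \cdot \mathrm{diag}(t,1)) \d \mu(z) \qquad (t \in \widehat{\bZ}^\times).
\]
Strong approximation gives $J(1) = E$. Since $\bA^\times = \bQ^\times \times \bR_{>0} \times \widehat{\bZ}^\times$, any character $\chi$ of $\widehat{\bZ}^\times$ extends to an idele class character of finite order, and $\int J(t) \chi(t) \d t$ is a constant multiple of the inner product of $(\chi \circ \det) F_1$ with $F_2$. These vectors lie in $\pi_f \otimes \chi$ and $\pi_g$. By hypothesis the two representations are not isomorphic, so they are orthogonal. Thus every Fourier coefficient of $J$ vanishes, whence $J(1) = 0$.
\end{proof}

\section{The minor arcs}
\label{minor}

Let $\cY = (\Gamma \backslash G) \times (\Gamma \backslash G)$, with the metric induced by a fixed left-invariant Riemannian metric on $G \times G$. The group $G$ acts on $\cY$ diagonally, on the right. An orbit $wG$ is \emph{periodic} if the stabiliser of $w$ is a lattice in $G$, and its \emph{volume} is then the covolume of that lattice with respect to a fixed Haar measure.

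We quote \cite[Theorem 1.1]{LMW2022} for the arithmetic lattice $\Gamma \times \Gamma$, having applied the map $\sigma \mapsto \sigma^{-1}$ to put the lattice on the left.

\begin{thm}[Lindenstrauss--Mohammadi--Wang] \label{LMW}
There exist $A \ge 1$, $\kappa > 0$ and a Sobolev norm $\cS$, depending only on $\cY$, with the following property. Let $z \in \cY$, let $R$ be sufficiently large in terms of $\cY$ and the injectivity radius at $z$, and let $T \ge R^A$. Then at least one of the following holds.
\begin{enumerate}[(i)]
\item For every smooth, compactly supported function $\varphi$ on $\cY$,
\[
\Bigl| \int_0^1 \varphi(z u(-x) a(1/T)) \d x - \int \varphi \d \mu \Bigr| \le \cS(\varphi) R^{-\kappa}.
\]
\item There is a point $w \in \cY$, at distance at most $R^A (\log T)^A T^{-1}$ from $z$, such that $wG$ is periodic of volume at most $R$.
\end{enumerate}
\end{thm}

The precise form of $\cS$ is immaterial. For some fixed $d \ge 1$, it is bounded by a constant times the supremum of the derivatives of order at most $d$, weighted by the $d$th power of the reciprocal of the injectivity radius. We use this larger norm from now on. By multiplying by cutoff functions with uniformly bounded derivatives, we see that (i) persists, up to a constant factor, when $\varphi$ and its derivatives merely decay rapidly in the cusps.

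We apply the theorem at the points
\[
z_\alpha = (\Gamma u(\alpha), \Gamma) \qquad (0 \le \alpha \le 1).
\]
These lie in a compact set, so the condition on $R$ is uniform in $\alpha$. The second alternative has a simple diophantine consequence.

\begin{lemma} \label{periodic}
Let $0 \le \alpha \le 1$ and $0 < \eta \le 1$. Suppose that $w \in \cY$ is within distance $\eta$ of $z_\alpha$, and that $wG$ is periodic of volume at most $R$. Then there exist integers $b$ and $q$ such that
\[
1 \le q \ll R, \qquad |\alpha - b/q| \ll \eta.
\]
\end{lemma}

\begin{proof}
We may write $w = (\Gamma \sigma_1, \Gamma \sigma_2)$, where $\sigma_1$ and $\sigma_2$ differ entrywise by $O(\eta)$ from $u(\alpha)$ and the identity, respectively. Put
\[
\sigma = \sigma_1 \sigma_2^{-1} = u(\alpha) + O(\eta).
\]
The stabiliser of $w$ is $\sigma_1^{-1} \Gamma \sigma_1 \cap \sigma_2^{-1} \Gamma \sigma_2$, which is conjugate to $\sigma^{-1} \Gamma \sigma \cap \Gamma$. The latter group therefore has index $O(R)$ in $\Gamma$.

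Let $v = \left( \begin{smallmatrix} 0 & 0 \\ 1 & 0 \end{smallmatrix} \right)$, so that $1 + Mv \in \Gamma$. By the pigeonhole principle, there is a positive integer $j \ll R$ for which $(1+Mv)^j = 1 + jMv$ lies in $\sigma^{-1} \Gamma \sigma$. With $q = jM$, it follows that $q \sigma v \sigma^{-1}$ has integer entries. On the other hand,
\[
\sigma v \sigma^{-1} = \begin{pmatrix} \alpha & -\alpha^2 \\ 1 & -\alpha \end{pmatrix} + O(\eta).
\]
We take $b$ to be the upper left entry of $q \sigma v \sigma^{-1}$.
\end{proof}

\begin{lemma} \label{minorbound}
There exists $\delta_1 = \delta_1(M) > 0$ such that if $y$ is sufficiently small then
\[
I(\alpha,h;y) \ll y^{\delta_1} \qquad (\alpha \in \fm, \ h \in \bZ).
\]
\end{lemma}

\begin{proof}
Apply Theorem \ref{LMW} with
\[
z = z_\alpha, \qquad T = 1/y, \qquad R = Q^{1/(2A)}.
\]
This is permissible, since $R$ is large and $R^A \le Q \le T$. If (ii) held, then Lemma \ref{periodic} would supply integers $b$ and $q$ with
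\[
1 \le q \ll Q^{1/2}, \qquad |\alpha - b/q| \ll Q^{1/2} (\log T)^A y.
\]
As $Q$ is a fixed power of $T$ and $y$ is small, this would place $\alpha$ in $\fM$. So (i) holds. Since $z_\alpha u(1) = z_\alpha$, we may replace $u(-x)$ there by $u(x)$.

For $t \ge 0$, define a function on $\cY$ by
\[
\varphi_t(z_1,z_2) = \phi_f(z_1 u(t)) \overline{\phi_f(z_1)} \cdot \overline{\phi_g(z_2 u(t))} \phi_g(z_2).
\]
The untranslated factors decay rapidly in the cusps, together with their derivatives, while derivatives of order $j$ of the translated factors are $O((1+t)^{2j})$. Hence
\[
\cS(\varphi_t) \ll (1+t)^{2d}.
\]
The integral of $\varphi_t$ factorises, and $\phi_f$ has mean zero, so Lemma \ref{decay} gives
\[
\int \varphi_t \d \mu \ll (1+t)^{-\theta}.
\]
By \eqref{commute} and (i), we now have
\begin{align*}
\int_0^1 \Phi(x+ty) \overline{\Phi(x)} \d x &= \int_0^1 \varphi_t(z_\alpha u(x) a(y)) \d x \\
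&\ll (1+t)^{-\theta} + (1+t)^{2d} R^{-\kappa}.
\end{align*}
Lemma \ref{vdC}, with $K = R^{\kappa/(4d)}$, yields
\[
|I(\alpha,h;y)|^2 \ll R^{-\kappa \theta/(4d)} + R^{-\kappa/2}.
\]
Finally, $R$ is a positive power of $1/y$ whose exponent depends only on $M$.
\end{proof}

Lemmas \ref{majorbound}, \ref{vanish} and \ref{minorbound} together establish Lemma \ref{key}.

\section{The sharp cutoff}
\label{cutoff}

We now prove Theorems \ref{thm1} and \ref{thm2}. Let $0 \le h \le X$ and $X < Y \le 2X$, and if $h=0$ then assume that $f$ and $g$ are inequivalent. Fix $t_0 \ge 1$ such that $W_f$ and $W_g$ are positive on $[t_0,\infty)$. We may suppose that $X \ge 2t_0$, and we put $y = t_0/X$.

Let $c_n$ be the coefficient of $e(\alpha n)$ in the sum in \eqref{unfold}. Lemma \ref{key} tells us that
\[
\sup_{\beta \in \bR} \Bigl| \sum_n c_n e(\beta n) \Bigr| \ll X^{1-\delta_0}.
\]
As in the usual proof of \eqref{Wilton}, this uniformity allows us to truncate:
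\begin{align*}
\sum_{X < n \le Y} c_n e(\alpha n) &= \int_0^1 \Bigl( \sum_n c_n e((\alpha+\beta) n) \Bigr) \Bigl( \sum_{X < m \le Y} e(-\beta m) \Bigr) \d \beta \\
&\ll X^{1-\delta_0} \log X.
\end{align*}
For real $x \in [X,2X]$, both $xy$ and $(x+h)y$ lie in $[t_0,3t_0]$. The reciprocal of $W_f(xy) W_g((x+h)y)$ is therefore $O(1)$ on this range, with derivative $O(1/X)$. Partial summation gives
\[
\sum_{X < n \le Y} \lambda_f(n) \overline{\lambda_g(n+h)} e(\alpha n) \ll X^{1-\delta_0} \log X.
\]
Take $\delta = \min \{ \delta_0/2, 1/4 \}$. The case $h \ge 1$ is Theorem \ref{thm2}, and Theorem \ref{thm1} follows from the case $h = 0$ by summing over dyadic intervals.

\section{Sums over primes}
\label{primes}

In this section $f$ and $g$ are as in Theorem \ref{thm3}. Put $L = \log X$ and
\[
\omega(n) = \lambda_f(n) \overline{\lambda_g(n)}, \qquad Z(s) = \sum_{n \ge 1} \omega(n) n^{-s}.
\]
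We require the Siegel--Walfisz theorem for Rankin--Selberg $L$-functions, due to Harcos and Thorner \cite{HT2025}. It has no main term here, since $f$ and $g$ are inequivalent, and it says that for any fixed $C > 0$ we have
\begin{equation} \label{SW}
\sum_{\substack{p \le x \\ p \equiv r \bmod q}} \omega(p) \log p \ll_C \frac x{(\log x)^C} \qquad (q \le (\log x)^C, \ (r,q) = 1).
\end{equation}
The implied constant is ineffective.

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\xi_1, \xi_2$ and $\zeta_1, \zeta_2$ be the reciprocal roots of the Hecke polynomials of $f$ and $g$ at $p$, some of which may vanish if $p \mid M$. All have modulus at most one, by Deligne \cite{Del1974} and newform theory. The Euler factor of $Z(s)$ at $p$ is
\[
(1 - \xi_1 \xi_2 \overline{\zeta_1 \zeta_2} p^{-2s}) \prod_{i,j=1}^2 (1 - \xi_i \overline{\zeta_j} p^{-s})^{-1}.
\]
Let $\nu(n)$ and $\ell(n)$ be the Dirichlet coefficients of $1/Z$ and $-Z'/Z$. The Euler product shows that
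\[
|\omega|, |\nu| \le \tau_6, \qquad |\ell| \le 6 \Lambda, \qquad \ell(p) = \omega(p) \log p,
\]
where $\Lambda$ is the von Mangoldt function. Higher prime powers are negligible so, by partial summation, it suffices to prove that
\begin{equation} \label{goal}
S := \sum_{n \le X} \ell(n) e(\alpha n) \ll X L^{-B}.
\end{equation}

Let $B_1$ be large in terms of $B$. Dirichlet's theorem provides coprime integers $b$ and $q$ such that
\[
1 \le q \le X L^{-B_1}, \qquad |\alpha - b/q| \le \frac{L^{B_1}}{qX}.
\]
If $q \le L^{B_1}$, then we split the sum into residue classes modulo $q$ and remove the factor $e((\alpha-b/q)n)$ by partial summation, at a total cost of $O(L^{2B_1})$. Partial sums of length at most $X^{1/2}$ are estimated trivially, and the rest by \eqref{SW} with $C$ large. This gives \eqref{goal}.

Now suppose that $q > L^{B_1}$. Let the superscripts $\flat$ and $\sharp$ denote restriction to $n \le X^{1/3}$ and $n > X^{1/3}$, respectively. Since $\nu$ is the Dirichlet inverse of $\omega$, and $\ell * \omega = \omega \log$, we have Vaughan's identity in the form
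\[
\ell = \ell^\flat + \nu^\flat * (\omega \log) - \nu^\flat * \ell^\flat * \omega + \ell^\sharp * (\nu^\sharp * \omega).
\]
The first term contributes $O(X^{1/3})$ to $S$. To the second and third we apply Theorem \ref{thm1} at the frequencies $m \alpha$, obtaining a contribution
\[
\ll X^\eps \sum_{m \le X^{2/3}} (X/m)^{1-\delta} \ll X^{1 - \delta/3 + \eps}.
\]
The last term gives a bilinear sum in which both variables exceed $X^{1/3}$, with coefficients bounded by $6L$ and $\tau_{12}$. The classical estimate for such sums \cite[Ch. 24--25]{Dav2000} depends on the coefficients only through their mean squares. It gives
\[
O\bigl( (X^{5/6} + X q^{-1/2} + (Xq)^{1/2}) L^{C_1} \bigr),
\]
for an absolute constant $C_1$. As $L^{B_1} < q \le X L^{-B_1}$, we again have \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Goldbach}]
Take $X = N$. Here $\omega(p)$ is real, and $|\omega(p)| \le 4$. For a set $\cE$ of primes, write
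\[
S_\cE(\alpha) = \sum_{p \in \cE, \: p \le N} e(\alpha p).
\]
The restriction estimate for the primes \cite{Bou1989, Gre2005} states that
\begin{equation} \label{restriction}
\int_0^1 |S_\cE(\alpha)|^{5/2} \d \alpha \ll N^{3/2} L^{-5/2},
\end{equation}
uniformly in $\cE$. Let $r(p)$ be the number of solutions to \eqref{ternary} with a given value of $p$. By orthogonality, Theorem \ref{thm3} and Parseval's identity,
\begin{equation} \label{balanced}
\sum_p \omega(p) r(p) \ll N L^{-4} \int_0^1 |S_\cA(\alpha) S_\cB(\alpha)| \d \alpha \ll N^2 L^{-4}.
\end{equation}

Let $\cE$ be the set of primes with $|\omega(p)| < \eps$. For each of these, one of $|\lambda_f(p)|$ and $|\lambda_g(p)|$ is less than $\eps^{1/2}$. The Sato--Tate law \cite{BGHT2011} therefore gives $S_\cE(0) \ll \eps^{1/2} N/L$, once $N$ is large in terms of $\eps$. By H\"older's inequality and \eqref{restriction},
\[
\sum_{p \in \cE} r(p) \le S_\cE(0)^{1/2} \int_0^1 |S_\cE|^{1/2} |S_\cA| |S_\cB| \d \alpha \ll \eps^{1/4} N^2 L^{-3}.
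\]
Fix $\eps$ so small that this sum is at most $\frac12 \eta N^2 L^{-3}$. Then
\[
\sum_p |\omega(p)| r(p) \ge \tfrac12 \eps \eta N^2 L^{-3}.
\]
In view of \eqref{balanced}, for large $N$ the primes with $\omega(p) > 0$ contribute at least $\frac15 \eps \eta N^2 L^{-3}$ to this sum, and so do those with $\omega(p) < 0$. Since $|\omega(p)| \le 4$, we may take $c = \eps \eta/20$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGHT2011} T. Barnet-Lamb, D. Geraghty, M. Harris and R. Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. Res. Inst. Math. Sci. \textbf{47} (2011), 29--98.

\bibitem{BM2023} V. Blomer and Ph. Michel, \emph{The unipotent mixing conjecture}, J. Anal. Math. \textbf{151} (2023), 25--57.

\bibitem{Bou1989} J. Bourgain, \emph{On $\Lambda(p)$-subsets of squares}, Israel J. Math. \textbf{67} (1989), 291--311.

\bibitem{CHH1988} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988), 97--110.

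\bibitem{Dav2000} H. Davenport, \emph{Multiplicative number theory}, 3rd edition, Springer, New York, 2000.

\bibitem{Del1974} P. Deligne, \emph{La conjecture de Weil. I}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{43} (1974), 273--307.

\bibitem{FKR2024} G. Forni, A. Kanigowski and M. Radziwi\l\l, \emph{Horocycle flows at product of two primes}, preprint, 2024.

\bibitem{FG2014} \'E. Fouvry and S. Ganguly, \emph{Strong orthogonality between the M\"obius function, additive characters and Fourier coefficients of cusp forms}, Compos. Math. \textbf{150} (2014), 763--797.

\bibitem{Goo1981} A. Good, \emph{Cusp forms and eigenfunctions of the Laplacian}, Math. Ann. \textbf{255} (1981), 523--548.

\bibitem{GL2026} A. Granville and Y. Lamzouri, \emph{Large values of exponential sums with multiplicative coefficients}, arXiv:2604.02306.

\bibitem{Gre2005} B. Green, \emph{Roth's theorem in the primes}, Ann. of Math. (2) \textbf{161} (2005), 1609--1636.

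\bibitem{Har2003} G. Harcos, \emph{An additive problem in the Fourier coefficients of cusp forms}, Math. Ann. \textbf{326} (2003), 347--365.

\bibitem{HT2025} G. Harcos and J. Thorner, \emph{A new zero-free region for Rankin--Selberg $L$-functions}, J. Reine Angew. Math. \textbf{822} (2025), 179--201.

\bibitem{HSZ2023} B. Huang, Q. Sun and H. Zhang, \emph{Analytic twists of $\GL_2 \times \GL_2$ automorphic forms}, Math. Nachr. \textbf{296} (2023), 2366--2394.

\bibitem{JLW2021} Y. Jiang, G. L\"u and Z. Wang, \emph{Exponential sums with multiplicative coefficients without the Ramanujan conjecture}, Math. Ann. \textbf{379} (2021), 589--632.

\bibitem{Jut1987} M. Jutila, \emph{On exponential sums involving the Ramanujan function}, Proc. Indian Acad. Sci. Math. Sci. \textbf{97} (1987), 157--166.

\bibitem{KM1996} D. Y. Kleinbock and G. A. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2 \textbf{171} (1996), 141--172.

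\bibitem{LMW2022} E. Lindenstrauss, A. Mohammadi and Z. Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, arXiv:2211.11099.

\bibitem{Mil2006} S. D. Miller, \emph{Cancellation in additively twisted sums on $\GL(n)$}, Amer. J. Math. \textbf{128} (2006), 699--729.

\bibitem{MV1977} H. L. Montgomery and R. C. Vaughan, \emph{Exponential sums with multiplicative coefficients}, Invent. Math. \textbf{43} (1977), 69--82.

\bibitem{Ram2000} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\SL(2)$}, Ann. of Math. (2) \textbf{152} (2000), 45--111.

\bibitem{Rob2026} N. Robles, \emph{A folklore conjecture on multiplicative exponential sums}, arXiv:2610.19464.

\bibitem{Sel1965} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. \textbf{8} (1965), 1--15.

\bibitem{Ven2010} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. (2) \textbf{172} (2010), 989--1094.

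\bibitem{Wil1929} J. R. Wilton, \emph{A note on Ramanujan's arithmetical function $\tau(n)$}, Proc. Cambridge Philos. Soc. \textbf{25} (1929), 121--129.

\end{thebibliography}
\end{document}
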